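\documentclass[11pt]{scrartcl}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\lrcorner$}}{\end{proof}}

\title{An Asymptotically Tight Degree Bound for Directed Cycle Packing: the Bermond--Thomassen Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1981, Bermond and Thomassen [J.~Graph Theory 1981] conjectured that every digraph of minimum out-degree at least $2k-1$ contains $k$ pairwise vertex-disjoint cycles. Alon [J.~Combin.\ Theory Ser.~B 1996] showed that minimum out-degree $64k$ suffices, and Buci\'c [Discrete Math.\ 2018] lowered this to $18k$. We prove that
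\[
2k+O\bigl(k^{3/4}\sqrt{\log k}\,\bigr)
\]
suffices, and thereby confirm the conjecture asymptotically.

Our first step is to prove the fractional relaxation of the conjecture, with no error term: every digraph of minimum out-degree $d$ has a fractional cycle packing of value at least $d/2$. This is a vertex-weighted counterpart of a theorem of Chv\'atal and Szemer\'edi on short cycles. We then show that, although fractional cycle packings cannot be rounded in general, this particular bound survives rounding up to a term of lower order.
\end{abstract}

\tableofcontents

\section{Introduction}

Two conjectures have guided the study of disjoint cycles in digraphs. Each of them names an obstruction to being acyclic and predicts that a large obstruction forces many disjoint cycles.

In the first, due to Younger~\cite{Younger}, the obstruction is the size $\tau(D)$ of a minimum feedback vertex set. Reed, Robertson, Seymour and Thomas~\cite{RRST} proved that $\tau(D)$ is bounded by a function of the maximum number $\nu(D)$ of disjoint cycles. Hatzel, Kreutzer, Milani and Muzi~\cite{HKMM} made this function elementary, and Campos, Ibiapina, Lopes, Nogueira and Sau~\cite{CILNS} recently announced a polynomial bound. A linear bound is impossible: the function is $\Omega(k\log k)$ by an observation of Alon (see~\cite{RRST,HKMM}).

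In the second conjecture, the obstruction is the minimum out-degree $\delta^+(D)$. This is the simplest lower bound on $\tau(D)$, since a sink of an acyclic digraph $D-X$ has all its out-neighbours in $X$. Here the dependence is linear, and the conjecture predicts it exactly.

\begin{conjecture}[Bermond and Thomassen~\cite{BT}]\label{conj:BT}
Every digraph of minimum out-degree at least $2k-1$ contains $k$ pairwise vertex-disjoint cycles.
\end{conjecture}

The bound would be tight, because the complete digraph on $2k-1$ vertices has out-degree $2k-2$ and only $k-1$ disjoint cycles. Thomassen~\cite{Thomassen} settled the case $k=2$ and proved that out-degree $(k+1)!$ suffices in general. The conjecture also holds for $k=3$, by Lichiardopol, P\'or and Sereni~\cite{LPS}, and for tournaments, by Bang-Jensen, Bessy and Thomass\'e~\cite{BBT}. For general digraphs, Alon~\cite{Alon} obtained the first linear bound, $64k$. To our knowledge, the best bound so far is $18k$, due to Buci\'c~\cite{Bucic}.

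Our main result determines the correct constant.

\begin{theorem}\label{thm:main}
There is a constant $c$ such that the following holds for every integer $k\ge2$. Every digraph of minimum out-degree at least
\[
b(k):=2k+c\,k^{3/4}\sqrt{\ln k}
\]
contains $k$ pairwise vertex-disjoint cycles.
\end{theorem}

We do not remove the error term, so Conjecture~\ref{conj:BT} in its exact form remains open.

Theorem~\ref{thm:main} can be read as a packing-covering duality in the style of~\cite{RRST,HKMM}. The cover is a feedback arc set, measured by its maximum out-degree instead of its size. The factor $2$ is again optimal.

\begin{corollary}\label{cor:duality}
Let $D$ be a digraph and let $k\ge2$. Then $D$ has $k$ pairwise vertex-disjoint cycles, or there is a set $F\subseteq E(D)$ such that $D-F$ is acyclic and every vertex is the tail of fewer than $b(k)=(2+o(1))k$ arcs of $F$.
\end{corollary}

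The proofs in~\cite{Alon,Bucic} repeatedly split the vertex set at random into parts which inherit their share of the out-degree. Splitting is almost free while the degree is large. The constant obtained is therefore decided by what can be proved for small degrees, and there the problem is no easier than the original one. We avoid small cases by passing to \emph{fractional} packings, for which we can prove the right bound for all degrees at once.

Since $\nu(D)$ is an integer, Conjecture~\ref{conj:BT} is equivalent to the inequality $\nu(D)\ge\delta^+(D)/2$. We prove this inequality for the fractional packing number $\nu^*(D)$.

\begin{theorem}\label{thm:light}
Let $D$ be a digraph with $\delta^+(D)\ge1$. For every function $w\colon V(D)\to\mathbb{R}_{\ge0}$, there is a cycle $C$ in $D$ with
\[
w(C)\le \frac{2\,w(V(D))}{\delta^+(D)}.
\]
Consequently, $\nu^*(D)\ge\delta^+(D)/2$.
\end{theorem}

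For constant $w$, Theorem~\ref{thm:light} is slightly weaker than the theorem of Chv\'atal and Szemer\'edi~\cite{CS} that an $n$-vertex digraph of minimum out-degree $d$ has a cycle of length at most $2n/(d+1)$. Their result is a step towards the Caccetta--H\"aggkvist Conjecture~\cite{CH}, and in that setting the factor $2$ is not expected to be tight (see Shen~\cite{Shen}). With arbitrary weights it is tight, even for small weighted portions of a large digraph, and we need a different argument. We grow balls in the metric given by $w$, as in Seymour's work on fractional cycle packings~\cite{Seymour}, and compare the ball around each vertex with the balls around all others.

Theorem~\ref{thm:main} does not follow from Theorem~\ref{thm:light} by a general rounding result, as the ratio $\nu^*(D)/\nu(D)$ is unbounded~\cite{KNSVY}. Instead, we remove cycles one at a time and apply Theorem~\ref{thm:light} afresh in each step, with weights that protect the vertices of smallest out-degree.

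Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} outlines the argument. We prove Theorem~\ref{thm:light} in Section~\ref{sec:light}. In Section~\ref{sec:small} we reduce Theorem~\ref{thm:main} to digraphs with few vertices, and in Section~\ref{sec:removing} we complete its proof. Section~\ref{sec:conclusion} contains some open questions.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Digraphs.}
Digraphs are finite and non-empty and have neither loops nor parallel arcs. Two opposite arcs are allowed and form a cycle of length two. Walks and cycles are directed, and \emph{disjoint} means vertex-disjoint. We write $N^+(v)$ and $N^-(v)$ for the sets of out-neighbours and in-neighbours of $v$, and $D[X]$ for the subgraph induced by $X$.

A digraph in which every vertex has an out-neighbour contains a cycle, and so does a digraph in which every vertex has an in-neighbour. Every closed walk with at least one arc contains a cycle.

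\paragraph{Weights and fractional packings.}
For $w\colon V(D)\to\mathbb{R}_{\ge0}$ and $X\subseteq V(D)$, we set $w(X):=\sum_{v\in X}w(v)$. The weight of a cycle $C$ is $w(C):=w(V(C))$.

A \emph{fractional cycle packing} assigns a non-negative real to each cycle so that the cycles through any one vertex receive at most $1$ in total. The largest possible sum over all cycles is $\nu^*(D)$. By linear programming duality, $\nu^*(D)$ is the minimum of $w(V(D))$ over all $w\colon V(D)\to\mathbb{R}_{\ge0}$ which give every cycle weight at least $1$.

\paragraph{Standard tools.}
We need the following two classical results; see, for example,~\cite{AS,JLR}.

\begin{lemma}[Chernoff bounds]\label{lem:chernoff}
Let $X$ be a binomial random variable with $\alpha\le\mathbb{E}[X]\le\beta$, and let $0<\eta<1$. Then $\Pr[X\le(1-\eta)\alpha]\le e^{-\eta^2\alpha/2}$ and $\Pr[X\ge2\beta]\le e^{-\beta/3}$.
\end{lemma}

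\begin{lemma}[Tur\'an]\label{lem:turan}
An undirected graph with $n$ vertices and average degree at most $t$ has an independent set of size at least $n/(t+1)$.
\end{lemma}

\section{Proof overview}\label{sec:overview}

Let $D$ have minimum out-degree $d$. If we could always find a cycle containing at most two out-neighbours of every vertex, then Conjecture~\ref{conj:BT} would follow by induction. Such a cycle need not exist. We show that one can achieve almost the same \emph{on average} over many cycles.

\subsection{Light cycles}

Suppose that every out-degree equals $d$, and let $\pi$ be a probability distribution on the vertices. Give each vertex $v$ the weight $w(v):=\pi(N^-(v))$. The total weight is $d$, and $w(C)$ is the expected number of out-neighbours that a vertex drawn from $\pi$ has on $C$. By Theorem~\ref{thm:light}, some cycle makes this expectation at most $2$. Thus, whichever vertices we currently wish to protect, there is a cycle whose removal costs them at most two out-neighbours on average.

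To prove Theorem~\ref{thm:light}, we scale $w$ so that all cycles have weight at least $1$, and regard $w(v)$ as the time needed to pass through $v$. We then explore $D$ from a vertex $a$ for time $1/2$. At each moment, either many vertices are being passed through, or the vertices already passed induce a subgraph of large minimum out-degree, which is heavy by induction. In both cases the exploration collects much weight. On the other hand, if $a$ reaches $v$ early, then $v$ reaches $a$ late. Comparing these two facts gives the theorem.

\subsection{From light cycles to disjoint cycles}

We choose $\pi$ by the method of exponential weights, so that it favours the vertices which have lost the most out-neighbours. Two things are needed for this method to work.

First, its error grows with the logarithm of the number of vertices. Following Thomassen~\cite{Thomassen} and Alon~\cite{Alon}, we use butterfly contractions to reduce to digraphs with at most $d^3$ vertices.

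Second, no single cycle may remove a large part of an out-neighbourhood. We ensure this by applying Theorem~\ref{thm:light} inside a random set of about a $1/\sqrt d$ fraction of the vertices. Sampling scales the minimum out-degree and the total weight by almost the same factor, so the bound on $w(C)$ barely changes. At the same time, \emph{every} cycle in the sample meets each out-neighbourhood in only $O(\sqrt d\,)$ vertices.

In this way we find about $d/4$ disjoint cycles whose removal leaves minimum out-degree $d/2-o(d)$. Induction on $d$ then finishes the proof.

\section{Light cycles and fractional packings}\label{sec:light}

The following lemma is a normalised form of Theorem~\ref{thm:light}.

\begin{lemma}\label{lem:cover}
Let $D$ be a digraph and let $w\colon V(D)\to\mathbb{R}_{\ge0}$ be such that $w(C)\ge1$ for every cycle $C$ of $D$. Then $w(V(D))\ge\delta^+(D)/2$.
\end{lemma}

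\begin{proof}
We use induction on $|V(D)|$. Let $d:=\delta^+(D)$ and $W:=w(V(D))$. There is nothing to prove if $d=0$, so let $d\ge1$. Then $D$ has at least two vertices and contains a cycle, and hence $W>0$.

Suppose that some vertex $v$ has weight at least $1/2$. Since $\delta^+(D-v)\ge d-1$, induction gives $W\ge 1/2+(d-1)/2=d/2$. We may therefore assume that
\begin{equation}\label{eq:half}
w(v)<1/2\qquad\text{for all }v\in V(D).
\end{equation}

For $a,v\in V(D)$, define the \emph{starting time} $s(a,v)$ as the minimum of $w(v_1)+\dots+w(v_{\ell-1})$ over all walks $(v_0,v_1,\dots,v_\ell)$ with $\ell\ge1$, $v_0=a$ and $v_\ell=v$. If there is no such walk, then $s(a,v):=\infty$. The \emph{finishing time} is $f(a,v):=s(a,v)+w(v)$.

A walk from $a$ to $v$ and a walk from $v$ to $a$ together form a closed walk, which contains a cycle. Therefore,
\begin{equation}\label{eq:roundtrip}
f(a,a)\ge1\qquad\text{and}\qquad f(a,v)+f(v,a)\ge1\qquad\text{for all }a,v\in V(D).
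\end{equation}

For $a\in V(D)$ and $0\le t<1/2$, let
\[
F_a(t):=\{v\mid f(a,v)\le t\}\qquad\text{and}\qquad B_a(t):=\{v\mid s(a,v)\le t<f(a,v)\}.
\]

\begin{claim}\label{cl:ball}
For all $a\in V(D)$ and $0\le t<1/2$, we have $|B_a(t)|+2\,w(F_a(t))\ge d$.
\end{claim}
\begin{claimproof}
Write $F:=F_a(t)$ and $B:=B_a(t)$. If $v\in N^+(a)$, then $s(a,v)=0$. If $v\in N^+(u)$ for some $u\in F$, then $s(a,v)\le f(a,u)\le t$. So all out-neighbours of the vertices in $F\cup\{a\}$ lie in $F\cup B$.

If $F$ is empty, then $N^+(a)\subseteq B$ and the claim holds. Otherwise, $\delta^+(D[F])\ge d-|B|$. By~\eqref{eq:roundtrip} we have $a\notin F$, so the induction hypothesis applies to $D[F]$ and yields $2w(F)\ge d-|B|$.
\end{claimproof}

We now integrate Claim~\ref{cl:ball} over $t\in[0,1/2)$. A vertex of weight $0$ never lies in $B_a(t)$ and so contributes nothing. Let $P$ be the set of vertices of positive weight. For $a,v\in P$, let $\ell(a,v)$ be the length of the interval $[s(a,v),f(a,v))\cap[0,1/2)$, which is empty if $s(a,v)=\infty$, and set
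\[
\varphi(a,v):=\frac{\ell(a,v)}{w(v)}+\max\{0,\,1-2f(a,v)\}.
\]
The vertex $v$ contributes $\ell(a,v)$ to the integral of $|B_a(t)|$, and $w(v)\max\{0,1-2f(a,v)\}$ to the integral of $2w(F_a(t))$. Hence,
\begin{equation}\label{eq:integral}
\sum_{v\in P}w(v)\,\varphi(a,v)\ge\frac d2\qquad\text{for all }a\in P.
\end{equation}

\begin{claim}\label{cl:pair}
For all $a,v\in P$, we have $\varphi(a,v)+\varphi(v,a)\le2$.
\end{claim}
\begin{claimproof}
Note that $\ell(a,v)\le w(v)$ and $\ell(v,a)\le w(a)$. Thus, if both $f(a,v)$ and $f(v,a)$ are at least $1/2$, then both summands are at most $1$.

Otherwise, we may assume by symmetry that $f(a,v)=1/2-x$ for some $0<x\le1/2$. Then $\varphi(a,v)=1+2x$. By~\eqref{eq:roundtrip}, we have $f(v,a)\ge1/2+x$, and so $s(v,a)\ge1/2+x-w(a)$. This implies $\ell(v,a)\le\max\{0,w(a)-x\}$. Using~\eqref{eq:half}, we obtain
\[
\varphi(v,a)=\frac{\ell(v,a)}{w(a)}\le\max\Bigl\{0,\,1-\frac{x}{w(a)}\Bigr\}\le1-2x.\qedhere
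\]
\end{claimproof}

Finally, we multiply~\eqref{eq:integral} by $w(a)$ and sum over all $a\in P$. By Claim~\ref{cl:pair},
\[
\frac{dW}{2}\le\sum_{a,v\in P}w(a)w(v)\,\varphi(a,v)=\sum_{a,v\in P}w(a)w(v)\,\frac{\varphi(a,v)+\varphi(v,a)}{2}\le W^2 .
\]
As $W>0$, we conclude that $W\ge d/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:light}]
Let $C$ be a cycle of minimum weight. If $w(C)=0$, then $C$ is as required. Otherwise, Lemma~\ref{lem:cover} applies to the function $w/w(C)$ and gives $w(V(D))/w(C)\ge\delta^+(D)/2$. The bound on $\nu^*(D)$ follows from Lemma~\ref{lem:cover} by duality.
\end{proof}

The complete digraph on $d+1$ vertices has $\nu^*=(d+1)/2$, so the bound on $\nu^*(D)$ is tight up to an additive $1/2$.

\section{Constructing a small digraph}\label{sec:small}

In this section we bound the number of vertices that we need to consider. The argument is not new: the contraction step is due to Thomassen~\cite{Thomassen} and the counting step to Alon~\cite{Alon}. We include a proof because we want to keep the out-degree unchanged even when there are cycles of length two.

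\begin{lemma}\label{lem:small}
Let $d\ge2$ be an integer and let $D$ be a digraph with $\delta^+(D)\ge d$ and $\nu(D)<d/2$. Then there is a digraph $D'$ on at most $d^3$ vertices such that $\nu(D')\le\nu(D)$ and every vertex of $D'$ has out-degree exactly $d$.
\end{lemma}

\begin{proof}
Among all digraphs $D'$ with $\delta^+(D')\ge d$ and $\nu(D')\le\nu(D)$, choose one with the fewest vertices and, subject to this, the fewest arcs. Every vertex of $D'$ has out-degree exactly $d$, as otherwise we could delete an arc. Every vertex has an in-neighbour, as otherwise we could delete that vertex. Let $n:=|V(D')|$, and let $S_v:=N^-(v)\cup\{v\}$ for $v\in V(D')$.

We show that each $D'[S_v]$ contains a cycle. This is clear if $v$ lies on a cycle of length two, so assume that it does not. It suffices to show that every $u\in N^-(v)$ has an in-neighbour in $N^-(v)$.

Suppose that some $u\in N^-(v)$ has none. Let $D''$ be obtained from $D'-u$ by adding the arc $(x,v)$ for every $x\in N^-(u)$. No new arc is a loop, because $(v,u)$ is not an arc of $D'$. No new arc is already present, by the choice of $u$. Hence, every vertex of $D''$ has out-degree $d$.

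All new arcs have head $v$, so a family of disjoint cycles in $D''$ uses at most one of them. Replacing this arc $(x,v)$ by the path $(x,u,v)$ gives equally many disjoint cycles in $D'$. Thus $\nu(D'')\le\nu(D')$, which contradicts the minimality of $n$.

Now let $G$ be the undirected graph on $V(D')$ in which distinct vertices $u$ and $v$ are adjacent if $S_u\cap S_v\neq\emptyset$. Every vertex lies in exactly $d+1$ of the sets $S_v$. So $G$ has at most $n\binom{d+1}{2}$ edges, and its average degree is at most $d^2+d$. By Lemma~\ref{lem:turan}, at least $n/(d^2+d+1)$ of the sets $S_v$ are pairwise disjoint. Each of them contains a cycle, and therefore
\[
n\le\nu(D')\,(d^2+d+1)<\frac d2\,(d^2+d+1)\le d^3.\qedhere
\]
\end{proof}

\section{Removing cycles}\label{sec:removing}

For an integer $d\ge2$, we define
\[
m:=\sqrt d,\qquad \eta:=\sqrt{\frac{8\ln d}{m}},\qquad \lambda:=\frac{\eta}{6m}\qquad\text{and}\qquad g(d):=d^{3/4}\sqrt{\ln d}.
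\]
Observe that $\eta d=\sqrt8\,g(d)$. We fix an integer $d_0\ge100$ such that $\eta\le1/1000$ whenever $d\ge d_0$.

In Sections~\ref{sec:sampling} and~\ref{sec:soft}, we assume that $d\ge d_0$ and that $D$ is a digraph on $n\le d^3$ vertices in which every vertex has out-degree exactly $d$. Since $\ln d=\eta^2m/8$, we then have
\begin{equation}\label{eq:entropy}
\frac{\ln n}{\lambda}\le\frac{18\,m\ln d}{\eta}=\frac94\,\eta d .
\end{equation}
For $U\subseteq V(D)$ and $x\in V(D)$, we write
\[
d_U(x):=|N^+(x)\setminus U|\qquad\text{and}\qquad\delta_U:=\min_{x\in V(D)}d_U(x).
\]
The minimum ranges over all vertices, including those in $U$. In particular, if $\delta_U>0$, then $D-U$ is non-empty and $\delta^+(D-U)\ge\delta_U$.

\subsection{Light cycles with few vertices in each neighbourhood}\label{sec:sampling}

We first strengthen the conclusion of Theorem~\ref{thm:light}, at a small cost in the weight of the cycle.

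\begin{lemma}\label{lem:thin}
Let $U\subseteq V(D)$ satisfy $\delta_U\ge d/3$, and let $w\colon V(D)\setminus U\to\mathbb{R}_{\ge0}$ have total weight $W$. Then $D-U$ contains a cycle $C$ such that
\begin{enumerate}
\item[(C1)] $\displaystyle w(C)\le\frac{1+\eta}{1-\eta}\cdot\frac{2W}{\delta_U}$, and
\item[(C2)] $|N^+(x)\cap V(C)|\le6m$ for every $x\in V(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p:=m/\delta_U$ and note that $p\le1$. Let $R$ contain each vertex of $V(D)\setminus U$ independently with probability $p$.

For every $x\in V(D)$, the variable $|N^+(x)\cap R|$ is binomial, and its mean lies between $p\delta_U=m$ and $pd\le3m$. By Lemma~\ref{lem:chernoff}, it is at most $(1-\eta)m$ with probability at most $e^{-\eta^2m/2}=d^{-4}$. It is at least $6m$ with probability at most $e^{-m}\le d^{-4}$. As $n\le d^3$, with probability at least $1-2/d$ we have
\begin{equation}\label{eq:sample}
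(1-\eta)m<|N^+(x)\cap R|<6m\qquad\text{for all }x\in V(D).
\end{equation}

By Markov's inequality, $w(R)\le(1+\eta)pW$ holds with probability at least $\eta/(1+\eta)$. Since $\eta\ge d^{-1/4}$, this probability exceeds $2/d$. So there is a set $R$ which satisfies both this bound and~\eqref{eq:sample}.

By~\eqref{eq:sample}, the set $R$ is non-empty and $\delta^+(D[R])>(1-\eta)m>0$. Theorem~\ref{thm:light} yields a cycle $C$ in $D[R]$ with
\[
w(C)\le\frac{2(1+\eta)pW}{(1-\eta)m}=\frac{1+\eta}{1-\eta}\cdot\frac{2W}{\delta_U}.
\]
This is (C1). Property (C2) follows from~\eqref{eq:sample}, because $V(C)\subseteq R$.
\end{proof}

\subsection{The soft minimum out-degree}\label{sec:soft}

Removing a cycle given by Lemma~\ref{lem:thin} may decrease $\delta_U$ by much more than $2$. We therefore track a smoothed version of $\delta_U$. It is an exponential potential of the kind used in Raghavan's method of pessimistic estimators~\cite{Raghavan}.

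\begin{definition}
For $U\subseteq V(D)$, the \emph{soft minimum out-degree} is
\[
\Psi(U):=-\frac1\lambda\ln\sum_{x\in V(D)}e^{-\lambda d_U(x)}.
\]
\end{definition}

Observe that $\Psi(U)\le\delta_U$. Further, $\Psi(\emptyset)=d-(\ln n)/\lambda\ge d-\frac94\eta d$ by~\eqref{eq:entropy}. The next lemma shows that a suitable cycle decreases $\Psi$ by little more than $2$.

\begin{lemma}\label{lem:step}
Let $U\subseteq V(D)$ satisfy $\delta_U\ge d/3$. Then $D-U$ contains a cycle $C$ with
\[
\Psi(U\cup V(C))\ge\Psi(U)-2-21\eta .
\]
\end{lemma}

\begin{proof}
For $x\in V(D)$, let $\pi(x):=e^{\lambda(\Psi(U)-d_U(x))}$. By the definition of $\Psi$, this is a probability distribution on $V(D)$. For $v\in V(D)\setminus U$, set
\[
w(v):=\sum_{x\in N^-(v)}\pi(x),
\]
where $N^-(v)$ is taken in $D$. Let $W$ be the total weight.

We first bound $W$. We have $d_U(x)=\Psi(U)+\frac1\lambda\ln\frac1{\pi(x)}$, and the entropy of a distribution on $n$ points is at most $\ln n$. Together with~\eqref{eq:entropy} and $d\le3\delta_U$, this gives
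\[
W=\sum_{x\in V(D)}\pi(x)\,d_U(x)\le\Psi(U)+\frac{\ln n}{\lambda}\le\delta_U+\frac94\eta d\le(1+7\eta)\,\delta_U .
\]
Let $C$ be the cycle obtained by applying Lemma~\ref{lem:thin} to $U$ and $w$. Write $r(x):=|N^+(x)\cap V(C)|$. By (C1),
\[
\sum_{x\in V(D)}\pi(x)\,r(x)=w(C)\le\frac{2(1+\eta)(1+7\eta)}{1-\eta}.
\]

By (C2), we have $0\le\lambda r(x)\le\eta$ for every $x$. For $0\le z\le\eta$, we have $e^z\le1+z+z^2\le1+(1+\eta)z$. Since $d_{U\cup V(C)}(x)=d_U(x)-r(x)$, it follows that
\[
e^{\lambda(\Psi(U)-\Psi(U\cup V(C)))}=\sum_{x\in V(D)}\pi(x)\,e^{\lambda r(x)}\le1+(1+\eta)\lambda\,w(C)\le e^{(1+\eta)\lambda w(C)}.
\]
Taking logarithms and using $\eta\le1/1000$, we obtain
\[
\Psi(U)-\Psi(U\cup V(C))\le\frac{2(1+\eta)^2(1+7\eta)}{1-\eta}\le2+21\eta.\qedhere
\]
\end{proof}

We apply Lemma~\ref{lem:step} repeatedly, until about half of the out-degree is used up.

\begin{lemma}\label{lem:halve}
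Let $q:=\lfloor d/4\rfloor$. Then $D$ contains $q$ disjoint cycles whose union has a vertex set $U$ with $\delta_U\ge d-2q-8\eta d$.
\end{lemma}

\begin{proof}
For $0\le i\le q$, we construct the vertex set $U_i$ of a union of $i$ disjoint cycles such that
\begin{equation}\label{eq:invariant}
\Psi(U_i)\ge d-\tfrac94\eta d-i\,(2+21\eta).
\end{equation}
We start with $U_0:=\emptyset$. Since $i\le d/4$, inequality~\eqref{eq:invariant} implies
\[
\delta_{U_i}\ge\Psi(U_i)\ge d-2i-8\eta d\ge d/3 .
\]
So, for $i<q$, Lemma~\ref{lem:step} provides a cycle $C$ in $D-U_i$ such that $U_{i+1}:=U_i\cup V(C)$ satisfies~\eqref{eq:invariant} for $i+1$. The set $U:=U_q$ is as required.
\end{proof}

\subsection{Completing the packing}

We now return to arbitrary digraphs and combine Lemmas~\ref{lem:small} and~\ref{lem:halve}.

\begin{theorem}\label{thm:nu}
For every integer $d\ge2$ and every digraph $D$ with $\delta^+(D)\ge d$, we have
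\[
\nu(D)\ge\frac d2-d_0\,g(d).
\]
\end{theorem}

\begin{proof}
We use induction on $d$. If $d<d_0$, then the right-hand side is negative, because $g(d)\ge1$. So let $d\ge d_0$. We may assume that $\nu(D)<d/2$. By Lemma~\ref{lem:small}, we may further assume that $D$ has at most $d^3$ vertices, all of out-degree exactly $d$.

Let $q$ and $U$ be given by Lemma~\ref{lem:halve}, and let $d':=\lceil d-2q-8\eta d\rceil$. Then $D-U$ is non-empty and $\delta^+(D-U)\ge d'$. Moreover,
\[
2\le d/3\le d'\le d/2+3\le0.6\,d,
\]
and so $g(d')\le0.6^{3/4}g(d)\le0.7\,g(d)$. Applying the induction hypothesis to $D-U$, we obtain
\[
\nu(D)\ge q+\frac{d'}2-d_0\,g(d')\ge\frac d2-4\eta d-0.7\,d_0\,g(d).
\]
Finally, $4\eta d=4\sqrt8\,g(d)\le12\,g(d)\le0.3\,d_0\,g(d)$, and the statement follows.
\end{proof}

It remains to express this bound in terms of $k$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $c>0$ so large that
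\[
2d_0\,(3+c)^{3/4}\sqrt{1+2\ln(3+c)}\le c .
\]
Let $k\ge2$, let $d:=\lceil b(k)\rceil=\lceil2k+c\,g(k)\rceil$, and let $D$ be a digraph with $\delta^+(D)\ge b(k)$. Then $\delta^+(D)\ge d$.

Since $g(k)\le k$, we have $d\le(3+c)k$. Since $\ln k>1/2$, we also have $\ln d\le(1+2\ln(3+c))\ln k$. By the choice of $c$, these two bounds give $d_0\,g(d)\le c\,g(k)/2$. Theorem~\ref{thm:nu} now yields
\[
\nu(D)\ge\frac{2k+c\,g(k)}2-\frac{c\,g(k)}2=k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:duality}]
Suppose that $\nu(D)<k$. By Theorem~\ref{thm:main}, every subgraph of $D$ has a vertex of out-degree less than $b(k)$. Deleting such vertices one by one, we obtain an ordering $v_1,\dots,v_n$ of $V(D)$ in which each $v_i$ has fewer than $b(k)$ out-neighbours $v_j$ with $j>i$. Let $F$ be the set of all arcs $(v_i,v_j)$ with $j>i$. Every arc of $D-F$ leads to an earlier vertex, so $D-F$ is acyclic.
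\end{proof}

\section{Conclusion}\label{sec:conclusion}

The minimum out-degree needed to force $k$ disjoint cycles is $(2+o(1))k$. By Theorem~\ref{thm:light}, any counterexample $D$ to Conjecture~\ref{conj:BT} must satisfy $\nu(D)<\delta^+(D)/2\le\nu^*(D)$. What remains of the conjecture is therefore a question about rounding.

Our error term balances two losses. Sampling down to out-degree $m$ costs about $d\sqrt{(\ln d)/m}$ in total. Allowing a cycle to contain about $m$ out-neighbours of one vertex costs about $\sqrt{dm\ln d}$. Neither loss occurs in the complete digraph, which suggests that a stability version of Lemma~\ref{lem:cover} could do better.

\begin{question}
Is there a constant $c$ such that minimum out-degree $2k+c$ forces $k$ disjoint cycles? Does Conjecture~\ref{conj:BT} hold for all sufficiently large $k$?
\end{question}

Lemma~\ref{lem:cover} itself may have a little room to spare. A positive answer to the following question would be tight for complete digraphs, and it would contain the theorem of Chv\'atal and Szemer\'edi~\cite{CS} as its unweighted case.

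\begin{question}
Does every digraph $D$ with $\delta^+(D)\ge1$ satisfy $\nu^*(D)\ge(\delta^+(D)+1)/2$?
\end{question}

\end{document}
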